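\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\PP}{\mathbb P}\newcommand{\Aff}{\mathbb A}
\newcommand{\DD}{\mathbb D}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cS}{\mathcal S}\newcommand{\fB}{\mathfrak B}
\newcommand{\sM}{\mathsf M}\newcommand{\one}{\mathbf 1}\newcommand{\ov}{\overline}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\hgt}{\operatorname{ht}}

\title{Noether normalization with conditions at the archimedean place}
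\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when an affine arithmetic variety has a Noether normalization for which the preimage of the unit polydisc lies in a given neighborhood of a compact set $K$. Over the integers of an imaginary quadratic field, the only obstruction is a nonzero regular function of absolute value less than one on $K$. The first $n-1$ parameters are small random perturbations of Donaldson sections, and the last is built on the resulting family of curves. The same construction proves Hilbert's lemniscate theorem in several complex variables.
\end{abstract}
\setcounter{section}{1}

A projective scheme over $\ZZ$ with $n$-dimensional fibers admits a finite morphism to $\PP^n_\ZZ$. This was shown by Chinburg, Moret-Bailly, Pappas and Taylor~\cite{CMPT} and by Gabber, Liu and Lorenzini~\cite{GLL}, and Bruce and Erman gave a probabilistic proof~\cite{BE}. Such a morphism controls the scheme at every finite place, but says nothing about its complex points. The authors of~\cite{CMPT} needed it for capacity theory, and their introduction ends by asking for a version with conditions at the infinite places. Write $\DD^n\subset\CC^n$ for the closed unit polydisc.

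\begin{question}\label{q}
Let $U$ be an $n$-dimensional affine variety, $K\subset U(\CC)$ a compact set, and $\Omega$ a neighborhood of $K$.
\begin{enumerate}
\item If $U$ is given over a ring of integers, when is there a Noether normalization $\pi\colon U\to\Aff^n$ over that ring with $\pi^{-1}(\DD^n)\subset\Omega$?
\item Over $\CC$, is there always one with $K\subset\pi^{-1}(\DD^n)\subset\Omega$?
\end{enumerate}
\end{question}

We call $K$ \textsf{polynomially convex} if for each $x\notin K$ some regular function $f$ on $U_\CC$ has $|f(x)|>\sup_K|f|$. Passing to the convex hull in this sense does not change sup norms. On curves, Question~\ref{q} is answered by Hilbert's lemniscate theorem~\cite{Hil} and the work of Fekete and Szeg\H o, Cantor and Rumely~\cite{FS,Can,Rum}. We therefore assume $n\ge2$ throughout.

For the arithmetic side, let $O\subset\CC$ be the ring of integers of an imaginary quadratic field.

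\begin{thmA}
Let $U$ be a normal integral affine scheme, flat and of finite type over $O$, such that $U\otimes_O\CC$ is smooth and connected of dimension $n$. For a polynomially convex compact set $K\subset U(\CC)$, the following are equivalent.
\begin{enumerate}
\item No nonzero $f\in\cO(U)$ satisfies $\sup_K|f|<1$.
\item For every neighborhood $\Omega$ of $K$ there is a finite morphism $\pi\colon U\to\Aff^n_O$ with $\pi^{-1}(\DD^n)\subset\Omega$.
\end{enumerate}
\end{thmA}

The implication (2)$\Rightarrow$(1) is Fekete's argument, and the content is the converse. The \emph{finite morphism capacity} of~\cite{CMPT} measures the existence of maps as in (2) on a fixed compactification. That paper compares it with sectional capacity, proves a converse inequality for curves, and asks about higher dimensions. Sectional capacity turns out not to give the right criterion (Example~\ref{ex:cap}). Theorem~A gives the right one, once the compactification is allowed to vary.

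For the complex side there is no obstruction.

\begin{thmB}
Let $U$ be a smooth connected complex affine variety of dimension $n$, and let $K\subset U$ be compact and polynomially convex. For every neighborhood $\Omega$ of $K$ there is a finite morphism $\pi\colon U\to\CC^n$ with
\[K\subset\pi^{-1}(\DD^n)\subset\Omega.\]
\end{thmB}

To our knowledge this was open even for $U=\CC^2$. Bishop~\cite{Bis} and Nivoche~\cite{Niv} approximate $K$ by a union of \emph{some} connected components of such a preimage, and Nivoche puts almost all zeros of $\pi$ near $K$. Bloom, Levenberg and Lyubarskii~\cite{BLL} treat circled sets in $\CC^2$. The difficulty in both theorems is to remove every stray component.

We follow the plan of~\cite{BE}: choose $n-1$ parameters at random, then find the last one from the torsion of a Picard group. Two new estimates make this work at the archimedean place. First, on a complete intersection curve of Donaldson sections, potential theory converges uniformly to that of the ambient variety. This lets us extend functions from one curve to all fibers over a polydisc. Second, the arithmetic Hodge index theorem upgrades the approximate orthogonality of a Fujita approximation to negative definiteness of the whole boundary.

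Combining Fujita approximation with Siu's inequality goes back to~\cite{BDPP}. For arithmetic uses of this circle of ideas, which control averages over Galois orbits, see~\cite{Chen,QY,Sza}. Our matrix $\Gamma$ is an analogue of the Green's matrix of Cantor and Rumely, and Lemma~\ref{patch} adapts the patching argument of~\cite{FS}. We work over $O$ so that Donaldson sections need not respect complex conjugation. We do not treat real places, and we give no bound on the degree of $\pi$.

This paper is organized as follows. \S\ref{s:back} collects the results that we quote. \S\ref{s:curve} proves the estimates on curves, and \S\ref{s:last} uses them to prove Theorem~B. \S\ref{s:geom} proves negative definiteness, \S\ref{s:prob} chooses the first $n-1$ parameters, and \S\ref{s:O} proves Theorem~A. \S\ref{s:ex} gives examples.

\section{Background}\label{s:back}

We put $dd^c=\frac i\pi\partial\bar\partial$ and abbreviate plurisubharmonic to psh. The letters $C,c$ denote positive constants that may change from line to line.

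Let $\cY$ be integral, projective and flat over $O$, of dimension $n+1$, with $Y=\cY\otimes_O\CC$ smooth. An arithmetic divisor $\ov G=(G,g)$ is an $\RR$-Cartier divisor with a Green function, so $g+\log|z|$ is smooth if $z$ is a local equation of $G$. The form $c_1(\ov G)$ is the smooth extension of $dd^cg$. We halve the usual intersection numbers, heights and volumes. Then, for $G=\sum G_iD_i$,
\begin{equation}\label{int}
\ov G\cdot\ov N_1\cdots\ov N_n=\sum_iG_i\hgt_{\ov N_1\cdots\ov N_n}(D_i)+\int_Yg\,c_1(\ov N_1)\wedge\dots\wedge c_1(\ov N_n).
\end{equation}
We write $\ov G\ge0$ if $G\ge0$ and $g\ge0$. We call $\ov G$ \textsf{nef} if $G$ is nef on fibers, $c_1(\ov G)\ge0$, and all algebraic points have nonnegative height. It is \textsf{ample} if $G$ is ample, $c_1(\ov G)>0$, and $(G,g-c)$ is nef for some $c>0$. A \textsf{small section} of $m\ov G$ is a rational function $f$ with $\dv f+mG\ge0$ and $|f|\le e^{mg}$. These notions extend to continuous Green functions. We use the following facts.

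\begin{enumerate}
\item[(a)] Nef divisors give nonnegative heights, and $\vol(\ov N)=\ov N^{n+1}$ for $\ov N$ nef. For $\ov N,\ov N'$ nef, $\vol(\ov N-\ov N')\ge\ov N^{n+1}-(n+1)\ov N^n\ov N'$ \cite{Zha,Yuan1}.
\item[(b)] If $\ov L$ is big, then on some birational model it is a sum of an ample $\QQ$-divisor, of volume as close to $\vol(\ov L)$ as we wish, and an effective class \cite{Yuan2,Chen}.
\item[(c)] If $\ov A$ is ample, then for some $c>0$ and all sufficiently divisible $d$, the group $H^0(dA)$ has a $\ZZ$-basis of sections of norm at most $e^{-cd}$ \cite{Zha}.
\item[(d)] Let $\cY$ be normal and let $R$ be a product of $n-1$ nef divisors that are big on $Y$. Then the form $(x,y)\mapsto x\cdot y\cdot R$ is not positive definite on any plane. This is a form of the Hodge index theorem \cite{Mor,YZ}.
\end{enumerate}

\begin{lemma}\label{berman}
Let $(Y,\omega_0)$ be a compact K\"ahler manifold and $h$ a smooth function. Let $u_*$ be the largest $\omega_0$-psh function below $h$, and suppose $u_*\le h-1$ on a set $Y_0$. Given $\delta,\Lambda>0$, there are smooth functions $u,\chi$ with $|u-u_*|\le\delta$ and $0\le\chi\le\delta$ such that $\omega=\omega_0+dd^cu$ and $\omega'=\omega-dd^c\chi$ are K\"ahler, and $\omega'^n\ge\Lambda\omega^n$ on $Y_0$.
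\end{lemma}
\begin{proof}
By~\cite{Ber}, the smooth solutions $u_\beta$ of $(\omega_0+dd^cu_\beta)^n=e^{\beta(u_\beta-h)}\omega_0^n$ converge uniformly to $u_*$ as $\beta\to\infty$. Take $u=u_\beta$ and $\chi=u_\beta-u_{\beta/2}+\delta/2$. Then $\omega'^n/\omega^n=\exp(\beta(h-u_*)/2+o(\beta))$.
\end{proof}

Let $A$ be a positive hermitian $\QQ$-line bundle on a projective $n$-fold. A \textsf{transverse sequence} consists, for each sufficiently divisible $d$, of holomorphic sections $s=(s_1,\dots,s_{n-1})$ of $dA$ with $\|s\|\le C$ and the following property. For each $k$, the derivative of $(s_1,\dots,s_k)$ has a right inverse of norm at most $Cd^{-1/2}$ wherever $\|(s_1,\dots,s_k)\|\le1/C$. Transverse sequences exist. Indeed, apply the perturbation theorem of~\cite{Aur} successively for $k=1,\dots,n-1$, and then the holomorphic correction of~\cite[Proposition 34]{Don}. Cauchy's estimates give $\|\nabla^js\|=O(d^{j/2})$. So transversality survives holomorphic perturbations of norm $o(1)$, and the smooth curve $V(s)$ has bounded geometry at the scale $d^{-1/2}$.

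Finally, we record a consequence of Nakai's criterion.
\begin{enumerate}
\item[(e)] On a projective scheme over a field, suppose a line bundle has a section with affine nonvanishing locus, and is ample on the zero locus of that section. Then it is ample.
\end{enumerate}

\section{Uniform estimates on transverse curves}\label{s:curve}

Let $Y$ be a smooth connected complex projective $n$-fold. Let $A$ be an effective ample $\QQ$-divisor with reduced support $Y_\infty$, and put $U=Y\setminus Y_\infty$. Let $\varphi$ be a Green function for $A$ with curvature $T>0$. For a $(1,1)$-form $\eta$, put $\tr\eta=\eta\wedge T^{n-1}/T^n$.

Fix a smooth psh exhaustion $\varrho\le C\varphi+C$ of $U$, and set $\varrho=+\infty$ on $Y_\infty$. Fix a regular value $a>\min\varrho$ and put $W=\{\varrho\le a\}$. Let $\lambda$ be a smooth function that is positive on $\{\varrho<a\}$ and zero elsewhere.

A real divisor $G$ supported on $Y_\infty$ has a unique Green function $g_G$ with
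\[\tr c_1(G,g_G)=\lambda g_G.\]
It is linear in $G$. By the maximum principle, $g_G\ge0$ if $G\ge0$, and
\begin{equation}\label{lower}
g_G\ge c\kappa(\varrho-a)\quad\text{if }G\ge\kappa A,\ \kappa>0,
\end{equation}
with $c$ independent of $\lambda$. Now replace $\lambda$ by $k\lambda$ and let $k\to\infty$. For $G\ge0$, the function $g_G$ decreases to the solution of the Dirichlet problem that vanishes on $W$. The limit is continuous on $Y$ apart from the fixed logarithmic poles, so the convergence is uniform by Dini's theorem.

Fix a transverse sequence and let $S=V(s)$. Constants in this section do not depend on $d$.

\begin{lemma}\label{div}
If $\eta$ is a smooth real $(1,1)$-form on $Y$ with $\tr\eta=0$, then every Lipschitz function $u$ on $S$ satisfies
\[\Big|\int_Su\eta\Big|\le Cd^{-1/2}\int_S(|u|+|\nabla u|)\,T.\]
\end{lemma}
\begin{proof}
View $\tau=\nabla s_1\wedge\dots\wedge\nabla s_{n-1}$ as a vector field with values in $K_Y+(n-1)dA$. Along $S$ it is holomorphic, tangent to $S$, and of size comparable to $d^{(n-1)/2}$. Work in a unitary frame at a point of $S$. For a normalizing constant $\kappa\ne0$, commuting derivatives gives
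\[\nabla_{\bar k}\nabla_js_i=0,\qquad\nabla_{\bar k}\nabla_l\nabla_js_i=\kappa d(\delta_{kl}\nabla_js_i+\delta_{kj}\nabla_ls_i)+O(d^{1/2}).\]
Thus $\nabla_{\bar k}\nabla_l\tau=\kappa d((n-1)\delta_{kl}\tau+dz_k\wedge\iota_l\tau)+O(|\tau|)$ as an $(n-1)$-form, where $\iota_l$ denotes contraction. In vector components this reads
\[\nabla_{\bar k}\nabla_l\tau^m=\kappa d(n\delta_{kl}\tau^m-\delta_{lm}\tau^k)+O(|\tau|).\]
Put $\xi=\sum\eta_{m\bar l}\nabla_l\tau^m$. As $\eta$ is traceless, $\nabla_{\bar k}\xi=\kappa nd\sum_m\eta_{m\bar k}\tau^m+O(d^{1/2}|\tau|)$. Hence $\alpha=\xi/\tau$ is a $(1,0)$-form on $S$ with $|\alpha|=O(d^{1/2})$. Its exterior derivative is a fixed nonzero multiple of $d\cdot\eta|_S$, up to $O(d^{1/2})T$. Apply Stokes' theorem to $u\alpha$.
\end{proof}

A smooth function $f$ of mean zero is $\tr dd^cv$ for some $v$. Applying the lemma to $dd^cv-fT$ and $u=1$ shows that
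\begin{equation}\label{equi}
d^{1-n}\int_SfT\longrightarrow\int_YfT^n\qquad\text{for all smooth }f.
\end{equation}

\begin{lemma}\label{sup}
If $\tr\eta=0$ and $d$ is large, there is a unique smooth $w$ on $S$ with $\eta|_S+dd^cw=\lambda wT$. It satisfies $\sup|w|=O(d^{-1/2}\log d)$, and each $C^k$ norm of $w$ is $d^{O(1)}$.
\end{lemma}
\begin{proof}
Norms below are $L^2$ norms on $S$. Solve $\tr dd^cv_0=\lambda v_0-1$ on $Y$. Apply Lemma~\ref{div} to $dd^cv_0-(\lambda v_0-1)T$ and $u^2$, and integrate $\int u^2dd^cv_0$ by parts. This gives
\[\int_Su^2(1-\lambda v_0)T\le C\|u\|\,\|\nabla u\|+Cd^{-1/2}\|u\|^2.\]
We obtain the uniform Poincar\'e inequality $\|u\|^2\le C\|\nabla u\|^2+C\int_S\lambda u^2T$, and with it existence and uniqueness.

For $k\ge0$ let $m(k)$ be the area of $\{w>k\}$. Test the equation against $(w-k)_+$. Lemma~\ref{div} and the Poincar\'e inequality give
\[\|(w-k)_+\|\le C_1d^{-1/2}m(k)^{1/2}.\]
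So $m(k+2C_1d^{-1/2})\le m(k)/4$. After $O(\log d)$ steps we reach $k=O(d^{-1/2}\log d)$ with $\|(w-k)_+\|\le d^{-1}$. Since $dd^c(w-k)_+\ge-CT$, the mean value inequality on balls of radius $cd^{-1/2}$ gives $(w-k)_+=O(d^{-1/2})$. The same applies to $-w$. Elliptic regularity on such balls bounds the derivatives.
\end{proof}

Let $g^S_G$ be the Green function of $G|_S$ with curvature $\lambda g^S_GT$. Taking $\eta=c_1(G,g_G)-\lambda g_GT$ in Lemma~\ref{sup} shows that
\begin{equation}\label{green}
g^S_G-g_G\longrightarrow0\quad\text{uniformly on }S.
\end{equation}

We now let the curve move. Let $\one$ be the canonical section of $dA$, so $\|\one\|=e^{-d\varphi}$, and put
\[\cS=\{(y,t)\in Y\times\CC^{n-1}:s_j(y)=t_j\one(y)\text{ for all }j\}.\]
Assume $S\cap Y_\infty$ is finite. Then $\cS$ is smooth and projective over $\CC^{n-1}$. It is the disjoint union of $U$, on which $t_j=s_j/\one$, and the reduced divisor $\cS_\infty=(S\cap Y_\infty)\times\CC^{n-1}$. Let $\cS_\Delta$ be the part over $\Delta=\{|t_j|<2\}$. We need the hypothesis
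\begin{equation}\tag{H}
\begin{gathered}
\text{there are a smooth function $v\ge0$ on $Y$ and $c_0>0$ such that}\\
\tr dd^cv\le-n\quad\text{and}\quad v+c_0\le\varphi\quad\text{on }\{\varrho\ge a\}.
\end{gathered}
\end{equation}

\begin{prop}\label{ext}
Assume \textup{(H)}, fix $a<a_1<a_2$, and let $d$ be large. There is an embedding
\[\Phi\colon\Delta\times(S\cap\{\varrho>a\})\to\cS_\Delta\]
over $\Delta$, holomorphic in $t$, that moves $x$ by at most $d^Ce^{-d\varphi(x)}$. Its image contains $\cS_\Delta\cap\{\varrho>a_1\}$.

Let $\sigma$ be a meromorphic $1$-form near $S\cap\{\varrho\ge a_1\}$, with at most simple poles, all on $Y_\infty$. There is a bounded function $E_\sigma(t,x)$, linear in $\sigma$ and zero for $x\in Y_\infty$, such that the local branches of $(\int\sigma+E_\sigma)\circ\Phi^{-1}$ are holomorphic on $\cS_\Delta\cap\{a_2<\varrho<\infty\}$. For $\sigma=\partial g^S_G$ with $G$ fixed, $\sup|E_\sigma|\to0$ as $d\to\infty$.
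\end{prop}
\begin{proof}
Embed $Y$ in projective space, and let $\Lambda_x$ be the hyperplane through $x\in S$ orthogonal to $S$. On $\{\varrho>a\}$ we have $\|\one\|\le e^{-c_0d}$, and each derivative of $\one$ costs a factor of at most $Cde^{C\varphi}$. By transversality and the implicit function theorem, $\Lambda_x\cap Y$ contains a unique point $\Phi(t,x)$ near $x$ at which $s=t\one$. This map has the stated properties.

Holomorphic functions on its image correspond to functions $H(t,x)$, holomorphic in $t$, with $\bar\partial H=\mu_t\partial H$ on $S$. Here the Beltrami coefficient $\mu_t$ is holomorphic in $t$, and it and its first two derivatives are at most $d^Ce^{-(d-C)\varphi}$. So we must solve
\[\bar\partial E=\mu_t(\sigma+\partial E).\]

Lemma~\ref{sup}, applied to $dd^cv-(\tr dd^cv)T$, gives $w=o(1)$ with $dd^c(v+w)\le-nT$ on $S\cap\{\varrho>a\}$. Regard $E$ as a section of $\mathcal N=\cO(-Y_\infty)|_S$, and multiply a fixed norm on this bundle by $e^{d(v+w)}$. By adjunction, $-K_S$ has a metric of curvature at least $-((n-1)d+C)T$. By transversality, this metric agrees with the one induced by $T$ up to factors $d^{O(1)}$. Thus $\mathcal N-K_S$ has curvature at least $(d-C)T$ on $S\cap\{\varrho>a\}$.

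H\"ormander's theorem~\cite[Ch.~VIII]{Dem} gives a linear right inverse $I$ of $\bar\partial$ on this surface, with weighted $L^2$ norm $d^{O(1)}$. By interior regularity, $I$ also has norm $d^{O(1)}$ from weighted $C^{1/2}$ forms supported in $\{\varrho\ge a_1\}$ to weighted $C^{3/2}$ sections on that set.

Let $\zeta$ be a cutoff supported in $\{\varrho>a_1\}$ and equal to $1$ near $\{\varrho\ge a_2\}$. The operator $E\mapsto I(\zeta\mu_t\partial E)$ has norm at most $e^{-c_0d/2}$. So a Neumann series, holomorphic in $t$, solves $E=I(\zeta\mu_t(\sigma+\partial E))$. If $\sigma=\partial g^S_G$, then $|\sigma|+|\nabla\sigma|\le d^Ce^{C\varphi}$. As $v$ is bounded and $v+c_0\le\varphi$, the weighted norm of $\zeta\mu_t\sigma$ is at most $e^{-c_0d/2}$. Since $v\ge0$ and $w=o(1)$, we get $\sup|E|\to0$.
\end{proof}

\section{The last parameter: proof of Theorem B}\label{s:last}

We keep the notation of \S\ref{s:curve}, and view sections of divisors supported on $Y_\infty$ as functions on $U$. An algebraic section on $\cS$ with no zero on $\cS_\infty$ has boundary values independent of $t$, since a polynomial without zeros is constant.

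\begin{prop}\label{core}
Assume \textup{(H)}. Let $G$ have positive coefficients on all components of $Y_\infty$, let $a'>a$, and suppose
\[\sup_Wg_G<m_1<m_2<\inf_{\varrho\ge a'}g_G.\]
Then the following holds for all large $d$ and all $G'$ in a fixed neighborhood of $G$.

Let $\gamma\in\RR$. For infinitely many $N$, let $M_N$ be an integral divisor supported on $Y_\infty$, with $M_N/N\to G'$. Let $h_N\in H^0(\cS,M_N)$ be algebraic with no zero on $\cS_\infty$. Suppose its norms on $S\cap Y_\infty$, for the Green function $g^S_{M_N}+\gamma N$, are $e^{o(N)}$.

Then for some $N$ and all large $k$ there is an algebraic $f\in H^0(\cS,kM_N)$ that agrees with $h_N^k$ on $\cS_\infty$ and satisfies, on $\{|t_j|\le1\}$,
\[|f|<e^{kN(\gamma+m_1)}\text{ where }\varrho\le a,\qquad|f|>e^{kN(\gamma+m_2)}\text{ where }\varrho\ge a'.\]
\end{prop}
\begin{proof}
Choose $m_0<m_0'<m_1$, $m_3>m_2$ and $a<a_1<a_2<a_3<a'$ such that $g_G<m_0$ on $\{\varrho\le a_3\}$ and $\inf_{\varrho\ge a'}g_G>m_3$. By \eqref{green}, the same bounds hold for $g^S_{G'}$, with room to spare.

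The function $g_N=g^S_{M_N}$ is harmonic on $S\cap\{\varrho>a\}$ apart from logarithmic poles. So $2\partial g_N$ has integral residues and imaginary periods. On an open Riemann surface, a holomorphic form can have prescribed periods on finitely many independent cycles, and a holomorphic function can have prescribed values at finitely many points. Working near $S\cap\{\varrho\ge a_1\}$, we first add a bounded form to move all periods into $2\pi i\ZZ$. We then exponentiate a primitive and correct its values on $Y_\infty$. This gives a nowhere vanishing section $u_N$ of $M_N$, equal to $h_N$ on $S\cap Y_\infty$, with
\[\log|u_N|=g_N+\gamma N+o(N),\qquad\sigma_N:=du_N/u_N=2\partial g_N+o(N).\]
The last error lies in a fixed finite-dimensional space of holomorphic forms.

By Proposition~\ref{ext}, $u=(u_Ne^{E_{\sigma_N}})\circ\Phi^{-1}$ is a nowhere vanishing holomorphic section of $M=M_N$ on $\cS_\Delta\cap\{\varrho>a_2\}$. It agrees with $h=h_N$ on $\cS_\infty$, because $E_{\sigma_N}$ vanishes there and $\Phi$ is tangent to the identity to high order. Fix $N$ large. Then $\log|u|<N(\gamma+m_0)$ where $a_2<\varrho\le a_3$, and $\log|u|>N(\gamma+m_3)$ where $\varrho\ge a'$.

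Let $\psi=\max(\log|u|,N(\gamma+m_0'))$, extended by the constant to $\{\varrho\le a_2\}$. This is a continuous psh metric on $M$ over $\cS_\Delta$. By (e), $M$ is relatively ample. So, after shrinking $\Delta$ slightly, some $k_0M-\cS_\infty-K_\cS$ has a fixed metric of positive curvature.

Let $\zeta(\varrho)$ increase from $0$ to $1$ inside $(a_2,a_3)$. On the weakly pseudoconvex manifold $\cS_\Delta$, H\"ormander's theorem solves $\bar\partial e=u^k\bar\partial\zeta$ with $e$ a section of $kM-\cS_\infty$. For the metric $k\psi$, the $L^2$ norm of $e$ is exponentially small in $k$. Away from the support of $\bar\partial\zeta$ the section $e$ is holomorphic, so $|e|\le e^{k\psi-ck}$ on the two sets in the statement. Hence $f=\zeta u^k-e$ is a holomorphic section with the required bounds.

By relative GAGA and Cartan's Theorem~B, $f-h^k$ is a combination of algebraic sections of $kM-\cS_\infty$ with coefficients holomorphic in $t$. Truncating their Taylor series makes $f$ algebraic.
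\end{proof}

If $K$ is polynomially convex, finitely many regular functions, each less than $1$ on $K$, have a common sublevel set inside $\Omega$. Taking a logarithm of a sum of squares of their powers gives a smooth psh exhaustion $\varrho$ of logarithmic growth and numbers $0<a<a'$ with
\begin{equation}\label{rho}
K\subset\{\varrho<0\},\qquad\{\varrho\le a'\}\subset\Omega,\qquad a\text{ a regular value}.
\end{equation}

\begin{proof}[Proof of Theorem B]
Choose a smooth compactification $Y$ whose boundary supports an ample effective divisor $A$. Rescale $\varrho$ so that it grows no faster than a Green function of $A$. Choose a Green function $g\ge\varrho$ of $A$ that equals $\varrho$ near $K$ and is very large on $\{\varrho\ge a\}$. Its psh envelope $g_*$ satisfies $\varrho\le g_*\le g$. The envelope is bounded in terms of the values of $g$ near $K$, so we may assume $g_*\le g-1$ on $\{\varrho\ge a\}$.

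Lemma~\ref{berman} gives a Green function $\varphi$ close to $g_*$, with curvature $T>0$, and a small function $v=\chi$. By the inequality of arithmetic and geometric means, $\tr dd^cv\le1-\Lambda^{1/n}$ on $\{\varrho\ge a\}$. Since $g_*\ge a>0$ there, (H) holds for small $\delta$ and large $\Lambda$. Also $\varphi<0$ on $K$.

Take a transverse sequence, perturbed so that $S\cap Y_\infty$ is finite. For large $d$ we have $|t_j|\le Ce^{d\varphi}<1$ on $K$. By \eqref{lower} and the limit $\lambda\to\infty$, we can choose $\lambda$ with $\sup_Wg_A<\inf_{\varrho\ge a'}g_A$.

Apply Proposition~\ref{core} with $G'=A$, $M_N=NA$ and $\gamma=0$. For $h_N$ take any section of $NA$ on $Y$ that has norm $1$ at the points of $S\cap Y_\infty$. Put $\pi=(t_1,\dots,t_{n-1},e^{-kNm_1}f)$. Since $f$ has no zero on $\cS_\infty$, the map $\pi$ is proper, hence finite. The bounds on $f$ give $K\subset\pi^{-1}(\DD^n)\subset\{\varrho<a'\}\subset\Omega$.
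\end{proof}

\section{Geometric analysis: negativity of the boundary}\label{s:geom}

In this section and the next two, $U$ and $K$ satisfy condition (1) of Theorem~A. Choose $\varrho,a,a'$ as in \eqref{rho}, and compact sets $K\subset K_1\subset K_2\subset K_3\subset\{\varrho<0\}$, each in the interior of the next. Choose a normal compactification $\cX$ of $U$ with smooth generic fiber. We may assume it carries an ample divisor $\ov D=(D,g_0)\ge0$ whose support is the boundary, with $g_0\ge1$. We omit pullbacks from the notation.

\begin{lemma}\label{margin}
There is $t_0\ge1$ such that, for all $m\ge1$, every $f\in\cO(U)$ with $|f|\le e^{mg_0}$ on $K_1$ is a section of $t_0mD$.
\end{lemma}
\begin{proof}
Fix a large integer $I$. Let $k$ be a multiple of $Im$ by a large constant, so that $|f|^I\le e^k$ on $K_1$. Consider the sums $\sum_{i=0}^Iw_if^i$, where the $w_i$ are small sections of $k\ov D$. There are at least $\exp(c(I+1)k^{n+1})$ tuples $(w_i)$. Each sum is at most $e^{Ck}$ on $K_1$, with $C$ independent of $I$.

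Cover $K$ by finitely many polydiscs and truncate Taylor series in degree $O(k)$. This shows that the sums lie in $\exp(C'k^{n+1})$ balls of radius $1/3$ for the sup norm on $K$. If $c(I+1)>C'$, two tuples give sums that differ by less than $1$ on $K$. By (1), these sums are equal. So $\sum w_if^i=0$, where the $w_i$ are now differences of small sections and are not all zero.

Intersecting $\dv w_i+k\ov D$ with $\ov D^n$ shows that each nonzero $w_i$ has order $O(k)$, in absolute value, along every boundary component. Two terms of the relation have the same order along a given component. So $f$ has a pole of order $O(k)=O(m)$ there.
\end{proof}

By compactness of normalized quasi-psh functions, there is $t_1\ge t_0$ with the following property:
\begin{equation}\label{BW}
\text{if $\psi$ is psh on $U(\CC)$, $\psi\le t_0g_0+O(1)$, and $\psi\le g_0$ on $K_1$, then $\psi\le t_1g_0$.}
\end{equation}
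Fix an integer $t_2\ge t_1+1$. Let $\ov L=(t_2D,g_L)$, where $g_L\ge g_0$, $g_L=g_0$ on $K_1$, and $g_L=t_2g_0$ off $K_2$. Let $\ov J=(D,g_J)\ge0$, where $g_J=0$ on $K_2$ and $g_J=g_0$ off $K_3$. By Lemma~\ref{margin} and \eqref{BW}, multiples of $\ov L+\ov J$ and of $\ov L$ have the same small sections. Hence
\begin{equation}\label{samevol}
\vol(\ov L+\ov J)=\vol(\ov L).
\end{equation}
Fix a multiple $\ov A_0=k_0\ov D\ge\ov L$ such that $\ov A_0-\ov L-\ov D$ and $\ov A_0-\ov L-\ov J$ are nef. Let $\omega_0$ be its curvature.

\begin{lemma}\label{fujita}
Given small $\epsilon>0$ and $\Lambda>0$, there is a normal model $\cY\to\cX$, isomorphic over $U$ and with smooth generic fiber, and an ample $\QQ$-divisor $\ov P=(P,g_P)$ on $\cY$, such that:
\begin{enumerate}
\item $\frac23\ov D\le\ov P\le\ov L$;
\item $(\ov E+\ov J)\cdot\ov P^n\le C\sqrt\epsilon$, where $\ov E=\ov L-\ov P$;
\item if $\omega=c_1(\ov P)$, there is a smooth $0\le\chi\le\frac18$ such that $\omega'=\omega-dd^c\chi$ is K\"ahler and $\omega'^n\ge\Lambda\omega^n$ off $K_2$.
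\end{enumerate}
Here $C$ does not depend on $\epsilon$, $\Lambda$ or $\cY$.
\end{lemma}
\begin{proof}
By (b), write $\ov L$ as an ample $\ov N$ of nearly the same volume plus an effective class. Choose $m$ such that $m\ov N$ and $m\ov D$ are generated by small sections. Let $V\ni1$ be the resulting finite set of small sections of $m\ov L$. Its base locus lies in the boundary. Resolve the base locus and the generic fiber by blowing up in the boundary, and let $mP_0$ be the polar divisor of $V$. Then $D\le P_0\le t_0D$, and $P_0$ is nef for the Green function $\frac1m\log\max_V|f|$.

Choose an ample $\ov A_1$ on this model with $0\le\ov A_1\le\ov D$, and put $P=(1-\eta)P_0+\eta A_1$ for a small rational $\eta$. Let $g_*$ be the largest psh function below $g_L$ with at most the growth of $P$. It dominates $(1-\eta)\psi+\eta g_{A_1}$ for each of the following functions $\psi$: the function $g_0$, the Green function of $P_0$ above, and $\frac1{km}\log|f|$ for $f$ a small section of $km\ov N$. Therefore $(P,g_*)\ge(1-\eta)\ov D$, the divisor $(P,g_*-c)$ is nef for some $c>0$, and $\vol(P,g_*)\ge(1-\eta)^{n+1}\vol(\ov N)$.

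By \eqref{BW}, $g_*\le g_L-1$ off $K_2$. The excess pole of $g_L$ may be truncated without changing $g_*$. So Lemma~\ref{berman} gives a smooth $g_P$ just below $g_*$ for which (1) and (3) hold, and $\ov P^{n+1}\ge\vol(\ov L)-\epsilon$.

Put $\ov F=\ov E+\ov J$. For $0\le x\le1$ we have $\ov P+x\ov F\le\ov L+\ov J$, and
\[\ov P+x\ov F=\big((1-x)\ov P+x\ov A_0\big)-x(\ov A_0-\ov L-\ov J)\]
is a difference of nef divisors. Since $\ov P\le\ov A_0$, fact (a) and \eqref{samevol} give
\[\ov P^{n+1}+(n+1)x\,\ov F\cdot\ov P^n-Cx^2\le\vol(\ov L)\le\ov P^{n+1}+\epsilon.\]
Take $x=\sqrt\epsilon$.
\end{proof}

We put $\ov A=(A,\varphi)=\ov P+\theta\ov A_0$ and $T=\omega+\theta\omega_0$, for a small rational $\theta>0$.

\begin{lemma}\label{H}
If $\theta$ is small, independently of $\cY$, and $\Lambda\ge(2n+4)^n$, then \textup{(H)} holds.
\end{lemma}
\begin{proof}
Let $v_1=\frac14(g_P-\frac12g_0)+\chi$. Then $0\le v_1\le\varphi-\frac14$, and
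\[\tr dd^cv_1\le2-\tfrac1{8k_0}\tr\omega_0-\tr\omega'.\]
At each point, either $\tr\omega_0\ge1/(2n\theta)$ or $T\le2\omega$. In the second case $\tr\omega'\ge\Lambda^{1/n}/2$ off $K_2$. So $\tr dd^cv_1\le-n$ off $K_2$.

The function $v_1$ tends to $+\infty$ along $Y_\infty$. Solving a Laplace equation gives a smooth $v_2\ge0$ on $Y$ with $\tr dd^cv_2\le-n$ off $K_2$. Take for $v$ a regularized minimum of $v_1$ and $v_2$, plus a small constant.
\end{proof}

The boundary components of $\cY$ need not be Cartier. To repair this, resolve the finitely many singular points of codimension two in the boundary~\cite{Lip}, all of which are vertical, and spread out. We get $\cY'\to\cY$, an isomorphism over $U$ and on generic fibers. We also get a closed vertical subset $\Sigma$ of the boundary, with $\dim\Sigma\le n-2$, away from which $\cY'$ is regular along the boundary.

Let $D_1,\dots,D_r$ be the boundary components of $\cY'$ that do not map into $\Sigma$. After enlarging $\Sigma$, each $D_i$ is of one of two types away from $\Sigma$. Either it is finite and birational over a boundary component of $\cY$, or it is \textsf{exceptional}, that is, fibered in curves over a vertical center of dimension $n-1$. In the second case we may assume that the degrees of the $D_j$ on each component of a fiber are proportional to their degrees on the generic fiber. Finally, blow up further over $\Sigma$ and normalize, so that each $D_i$ extends to an effective Cartier divisor. We keep the name $D_i$, since $\ov A^{n-1}$ kills all cycles over $\Sigma$.

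Give $D_i$ the Green function $g_i=g_{D_i}$ of \S\ref{s:curve}; it is zero if $D_i$ is vertical. By \eqref{int},
\[\Gamma_{ij}:=\ov D_i\cdot\ov D_j\cdot\ov A^{n-1}-\int_Y\lambda g_ig_jT^n=\hgt_{\ov D_j\ov A^{n-1}}(D_i).\]
This matrix is symmetric. For $i\ne j$ we have $\Gamma_{ij}=\hgt_{\ov A}(D_i\cdot D_j)+\int_{D_i}g_jT^{n-1}\ge0$.

To study $\Gamma$ we need a version of Picone's inequality. On a regular model, let $\ov G=(\sum G_iZ_i,g)$ and $\ov B=(\sum B_iZ_i,\beta)$, where the $Z_i$ are distinct prime divisors, $B_i>0$ and $\beta>0$. For a product $\Pi$ of $n$ arithmetic divisors, with curvature product $c_1(\Pi)$, put
\[\sM(\Pi)=\sum_i\frac{G_i^2}{B_i}\hgt_\Pi(Z_i)+\int\frac{g^2}\beta\,c_1(\Pi).\]

\begin{lemma}\label{picone}
If $R$ is a product of $n-1$ nef divisors, then $\ov G^2\cdot R\le\sM(\ov B\cdot R)$.
\end{lemma}
\begin{proof}
Put $u_i=G_i/B_i$, $w=g/\beta$ and $\Theta=c_1(R)$. By \eqref{int},
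\[\ov G^2R-\sM(\ov BR)=\sum_iG_i\hgt_{(\ov G-u_i\ov B)R}(Z_i)+\int w\big(\beta c_1(\ov G)-gc_1(\ov B)\big)\wedge\Theta.\]
The divisor $G-u_iB$ does not contain $Z_i$. So the sum over $i$ equals
\[-\sum_{i<j}B_iB_j(u_i-u_j)^2\hgt_R(Z_i\cdot Z_j)+\sum_iG_i\int_{Z_i}(g-u_i\beta)\Theta.\]
We claim that the archimedean terms add up to $-\int\beta^2dw\wedge d^cw\wedge\Theta$, which proves the lemma.

We may pass to a log resolution of the complex fiber, since $\Theta$ vanishes on exceptional divisors. Apply Stokes' theorem to $w(\beta d^cg-gd^c\beta)\wedge\Theta=w\beta^2d^cw\wedge\Theta$, outside tubes of radius $\delta$ around the $Z_i$. Locally the $1$-form is $\sum a_id^c\log|z_i|$ plus a form with logarithmic coefficients. The function $a_i$ is $O(1+\sum_{j\ne i}|\log|z_j||)$, and it tends to $G_i(g-u_i\beta)$ along $Z_i$. By dominated convergence, the boundary of the $i$th tube contributes $G_i\int_{Z_i}(g-u_i\beta)\Theta$ in the limit. The other terms on that boundary are $O(\delta\log\delta)$. The claim follows.
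\end{proof}

\begin{prop}\label{neg}
If $\theta$ is small, and then $\epsilon$ is small and $\lambda_0=\min_{K_3}\lambda$ is large, the matrix $\Gamma$ is negative definite.
\end{prop}
\begin{proof}
Suppose not. The off-diagonal entries are nonnegative, so there is a nonzero vector $b\ge0$ with $b^{\mathsf T}\Gamma b\ge0$. Put $\ov G=(G,g)=\sum b_i\ov D_i\ge0$. We drop the bars, and put
\[q_k=G^2P^kA_0^{n-1-k},\qquad\ell=\sum_{k=0}^nG\,P^kA_0^{n-k}.\]
If $\ell=0$, then $b$ is supported on exceptional $D_i$, since $P$ is ample on $\cY$. Then $G^2A^{n-1}<0$, because the exceptional curves of a surface resolution are negative definite. So $\ell>0$. Constants below do not depend on $\cY$, $\epsilon$ or $\lambda$. All products of $n+1$ factors $P$ and $A_0$ lie between fixed positive bounds.

\emph{Step 1: the self-intersections.} By (d), $q_k\le C\ell^2$ for all $k$. Moreover
\[\sum_k\binom{n-1}k\theta^{n-1-k}q_k=G^2A^{n-1}\ge\int\lambda g^2T^n\ge0.\]
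Hence $|q_k|\le C_\theta\ell^2$ and $\int\lambda g^2T^n\le C\ell^2$.

\emph{Step 2: an $L^2$ bound for $A_0$.} Define $\sM$ using $B=E+D$. We compute on a regular alteration~\cite{dJ} and divide by its degree. The divisor terms of $\sM(A_0^n)$ involve only the multiplicities of $G$ along the boundary components of $\cX$. These are at most $C\ell$, as $G\ge0$. For the same reason $\int g\,\omega_0^n\le\ell$.

Let $\psi$ be a smooth function of mean zero on the complex fiber of $\cX$. Solve $dd^cw\wedge\omega_0^{n-1}=\psi\omega_0^n$ with $w$ of mean zero, and put $H=(0,w)$. By (d), the quadratic form $x\mapsto(xA_0^n)^2/A_0^{n+1}-x^2A_0^{n-1}$ is positive semidefinite. It is at most $C_\theta\ell^2$ at $G$ and at most $C\|\psi\|_2^2$ at $H$, and $HA_0^n=0$. So $|GHA_0^{n-1}|\le C_\theta\ell\|\psi\|_2$.

On the other hand, $GHA_0^{n-1}$ is $\int g\psi\,\omega_0^n$ plus the integrals of $w\omega_0^{n-1}$ over the boundary components of $\cX$, weighted by the multiplicities of $G$. By the Poincar\'e--Lelong formula, each of these integrals is $O(\|\psi\|_2)$. By duality, $\int g^2\omega_0^n\le C_\theta\ell^2$. Thus $\sM(A_0^n)\le C_\theta\ell^2$.

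\emph{Step 3: an $L^2$ bound for $P$.} We have $B=L+D-P$, and $A_0-L-D$ is nef. Lemma~\ref{picone} with $R=P^kA_0^{n-1-k}$ therefore gives
\[\sM(P^{k+1}A_0^{n-1-k})\le\sM(P^kA_0^{n-k})-q_k.\]
Summing over $k$ gives $\sM(P^n)\le C_\theta\ell^2$.

\emph{Step 4: $GP^n$ is small.} Split the expression \eqref{int} for $GP^n$ into the integral over $K_3$ and the rest. On the rest, $B$ agrees with $E+J$. By Cauchy--Schwarz and Lemma~\ref{fujita}(2), the rest is at most $\sM(P^n)^{1/2}((E+J)P^n)^{1/2}\le C_\theta\epsilon^{1/4}\ell$. By Step 1, the integral over $K_3$ is at most $\int_{K_3}gT^n\le C\lambda_0^{-1/2}\ell$. Hence
\[GP^n\le C_\theta(\epsilon^{1/4}+\lambda_0^{-1/2})\ell.\]

\emph{Step 5: $GP^n$ is large.} Write $\langle x,y\rangle=xyA^{n-1}$. The classes $G$ and $A_0$ have nonnegative square and pair nonnegatively with $P$. By (d), the orthogonal complement of $P$ is negative semidefinite. Projecting to it and applying Cauchy--Schwarz gives
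\[\langle G,A_0\rangle\langle P,P\rangle\le2\langle G,P\rangle\langle A_0,P\rangle.\]
So $\langle G,A_0\rangle\le C_1\langle G,P\rangle$, with $C_1$ independent of $\theta\le1$. Expanding $A=P+\theta A_0$ gives $\langle G,P\rangle\le GP^n+n\theta\langle G,A_0\rangle$. If $\theta\le1/(2nC_1)$, then $\langle G,A_0\rangle\le2C_1GP^n$, and so $\ell\le C_\theta GP^n$. This contradicts Step 4.
\end{proof}

Fix such $\theta$, $\epsilon$ and $\cY$, with (H) holding. Let $\delta_i=D_i\cdot A^{n-1}$, computed on $Y$; it is zero for vertical $D_i$. Define $b$ by $\Gamma b=-\delta$. Since $-\Gamma$ is positive definite with nonpositive off-diagonal entries, its inverse has nonnegative entries. So $b\ge0$.

In fact $b>0$. Otherwise, the equations indexed by $I=\{i:b_i=0\}$ show that the $D_i$ with $i\in I$ are vertical, and that $\Gamma_{ij}=0$ for $i\in I$, $j\notin I$. If $m_j$ is the multiplicity of $A$ along $D_j$, then $\sum_{j\in I}\Gamma_{ij}m_j=\hgt_{\ov A}(D_i)\ge0$ for $i\in I$. This contradicts negativity.

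As $\lambda$ is scaled to infinity, the entries of $\Gamma$ decrease to a limit. The limit is still negative definite, since its off-diagonal entries are nonnegative. So $b$ converges to a positive vector. By \eqref{lower}, we can fix $\lambda$ so that $G=\sum b_iD_i$ satisfies
\begin{equation}\label{gap}
\sup_Wg_G<\inf_{\varrho\ge a'}g_G.
\end{equation}

\section{Probabilistic analysis: the first $n-1$ parameters}\label{s:prob}

\begin{prop}\label{bertini}
There is a transverse sequence with $s_j\in H^0(\cY,dA)$ such that $V(s)$
\begin{enumerate}
\item misses $\Sigma$, and meets the center of each exceptional $D_i$ in a finite set;
\item meets each vertical boundary component of $\cY$ in an irreducible curve;
\item meets each horizontal boundary component in an irreducible curve that is finite over $\ZZ$ and lies on no other component.
\end{enumerate}
\end{prop}
\begin{proof}
Replace $A$ by a very ample multiple. Let $Z_h$ be the union of the horizontal boundary components. Choose general sections $x_0,\dots,x_{n-1}$ of $A$. Let $N_0$ be divisible by all primes under $\Sigma$ or a vertical boundary component, and by all primes over which the $x_j$ have a common zero on $Z_h$.

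\emph{Primes dividing $N_0$.} By~\cite{CP}, a hypersurface section of an irreducible variety of dimension at least two over a finite field is irreducible with asymptotic probability one. It contains a given positive-dimensional subvariety with probability tending to zero, and it avoids a given finite set with positive limiting probability. Cutting $n-1$ times, we find sections modulo $p$, for each $p\mid N_0$, whose common zeros satisfy (1) and (2) and meet $Z_h$ in a finite set. We require $s_j$ to reduce to a power of the $j$th section.

\emph{Auxiliary primes.} Let $Z$ be the normalization of a horizontal component, and let $F_Z$ be its field of constants. By the uniform position principle and Hilbert irreducibility, we may choose the $x_j$ so that $Z_\QQ\cap V(x_1,\dots,x_{n-1})$ is a transverse intersection, equal to the spectrum of an extension of $F_Z$ with full symmetric Galois group. Choose a prime $\mathfrak q$ of $F_Z$ inert in this extension, over a large rational prime $q\nmid N_0$. Use different $q$ for different $Z$.

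The fiber $Z_{\mathfrak q}$ meets $V(x_1,\dots,x_{n-1})$ in a single point $\xi$, which maps to no other component. At $\xi$ the scheme $Z$ is regular with parameters $q,x_1,\dots,x_{n-1}$. We require, modulo $q^2$,
\[s_j\equiv x_j^d+x_{j+1}x_0^{d-1}\quad(j<n-1),\qquad s_{n-1}\equiv x_{n-1}^d+qx_0^d.\]
Modulo $q$, the $s_j$ have the same common zeros as $x_1,\dots,x_{n-1}$. Their linear parts at $\xi$ are independent, so $Z\cap V(s)$ is regular at $\xi$. If $Z\cap V(s)$ is finite over $\ZZ$, each of its components passes through $\xi$, so it is irreducible. It remains to obtain finiteness over $\ZZ[1/N]$, where $N=N_0\prod q^2$.

\emph{The remaining primes.} Start from a complex transverse sequence. By (c), for small $c>0$, we can move each section by at most $e^{-2cd}$ to an integral section in the required class modulo $N$. We can then add $N$ times any combination of the small basis with coefficients in $[1,e^{cd}]$, at a total cost of $o(1)$. We choose the $s_j$ in turn so that
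\[\Theta_j=Z_h\cap V(x_0,\dots,x_{n-1-j},s_1,\dots,s_{j-1})\]
is finite over $\ZZ[1/N]$ for $j=1,\dots,n$. This holds for $j=1$, and the case $j=n$ is our goal.

Suppose $\Theta_j$ is finite. Put $x=x_{n-1-j}$ and define $\Xi$ by omitting $x$ from the equations, so that $\Theta_j=\Xi\cap V(x)$. The fibers of $\Xi$ have dimension at most one, and we must choose $s_j$ to vanish on no curve in them. All components of $\Theta_j$ are horizontal, and there are $d^{O(1)}$ of them. Random coefficients therefore give a section $s_j'$ that vanishes on none of them. By the arithmetic B\'ezout inequality, $V(s_j')\cap\Theta_j$ lies over $d^{O(1)}$ primes.

Put $s_j=s_j'+Nx\sum a_ke_k$, where $(e_k)$ is the small basis of $H^0((d-1)A)$ and the $a_k$ are independent and uniform in $[1,e^{cd}]$. Every curve in a fiber of $\Xi$ meets $\Theta_j$, where $s_j=s_j'$. So only the $d^{O(1)}$ curves over the primes just found are at risk. On each of these curves $x$ is not identically zero, and the $e_k$ span a space of dimension at least $d$. Hence $s_j$ vanishes on it with probability at most $(\frac12+o(1))^d$. A union bound finishes the induction.
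\end{proof}

Fix such a sequence, and regard $V(s)$ as a subscheme of $\cY'$. Let $\Gamma^S_{ij}$ be the height of the cycle $D_i\cdot V(s)$ for $(D_j,g^S_{D_j})$. We claim that
\begin{equation}\label{conv}
d^{1-n}\Gamma^S\longrightarrow\Gamma.
\end{equation}
By transversality, the mean of $|\log\|s_k\||$ on $V(s_1,\dots,s_{k-1})$ is bounded. Applying \eqref{int} to each $s_k$ in turn gives
\[\ov D_i\cdot\ov D_j\cdot V(s)=d^{n-1}\ov D_i\cdot\ov D_j\cdot\ov A^{n-1}+O(d^{n-2}).\]
By \eqref{green}, replacing $g_i,g_j$ by $g^S_{D_i},g^S_{D_j}$ changes this by $o(d^{n-1})$, as all the curvature forms are bounded. Subtracting $\int_S\lambda g^S_{D_i}g^S_{D_j}T$ and using \eqref{equi} proves \eqref{conv}.

So for large $d$ the matrix $\Gamma^S$ is negative definite, and the solution $b^S$ of $\Gamma^Sb^S=-d^{n-1}\delta$ is positive and tends to $b$. Let $\fB$ be the reduced intersection of $V(s)$ with the boundary of $\cY'$. It has dimension one. By Proposition~\ref{bertini} and the choice of $\Sigma$, each of its components lies in some cycle $D_i\cdot V(s)$. On all components of that cycle, a combination of the $D_j$ has height of the same sign. Consequently:
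\begin{itemize}
\item $M=\sum b_i^SD_i$, with Green function $g^S_M+1$, has height zero on every component of $\fB$;
\item some positive integral combination $B'$ of the $D_i$ has negative degree on every vertical component of $\fB$.
\end{itemize}
For the second statement, take a multiple of a rational vector close to $-(\Gamma^S)^{-1}(1,\dots,1)+b^S$.

\section{Proof over $O$}\label{s:O}

Put $t_j=s_j/\one\in\cO(U)$. Let $\cS_O$ be the closure of the graph of $t$ in $\cY'\times\Aff^{n-1}$. Its complex fiber is $\cS$, and the complement of $U$ in it is contained in $\fB\times\Aff^{n-1}$.

\begin{lemma}\label{unit}
Let $M'$ be a positive rational combination of the $D_i$, of degree zero on the vertical components of $\fB$, and let $g'$ be a Green function for it on $S$. For infinitely many $N$ there is $h\in H^0(\cS_O,NM')$ with no zero on the boundary, such that at each complex point of a horizontal component $\fB_i$,
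\[\log\|h\|=-N\,\frac{\hgt_{(M',g')}(\fB_i)}{\#\fB_i(\CC)}+o(N).\]
\end{lemma}
\begin{proof}
A line bundle on a one-dimensional projective $\ZZ$-scheme is torsion if it has degree zero on all vertical components. This follows from the finiteness of class groups and of Jacobians over finite fields; see~\cite{MB} and compare~\cite[\S7]{BE}. So a multiple of $M'$ has a generator on $\fB$. The sum of its logarithmic norms over $\fB_i(\CC)$ is minus the height of $\fB_i$. The units of $\fB$ give a subgroup of finite index in the product of the unit groups of the fields of the $\fB_i$. By Dirichlet's theorem, a high power of the generator times a unit has the stated norms. Pull it back to the reduced boundary of $\cS_O$. It is enough to lift some power of this section.

For large $N_1$, the divisor $N_1M'-B'$ is effective with support the boundary, and it is relatively ample on the boundary. As $U$ is affine, it is ample over $\Aff^{n-1}$ by (e). Also $M'$ is relatively nef. By Fujita vanishing~\cite{Kee}, there is $k$ with $H^1(\cS_O,NM'-kB')=0$ for all sufficiently divisible $N$. So it suffices to lift a power to the scheme $kB'$.

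Filter the structure sheaf of $kB'$ by powers of the nilradical. The successive obstructions lie in first cohomology groups of coherent sheaves. These are finite $\ZZ[t]$-modules, and they vanish over $\QQ$ because the boundary is finite over $\Aff^{n-1}_\QQ$. So they are killed by an integer, and a power lifts.
\end{proof}

The map $(t,h)\colon U\to\Aff^n$ is proper, hence finite. Proposition~\ref{core} will produce a function with the right size but with denominators. The next lemma removes them.

\begin{lemma}\label{patch}
Let $R$ be a normal domain, finite over a polynomial ring $\ZZ[t_1,\dots,t_{n-1},h]$. Let $f\in R\otimes\QQ$ satisfy $\nu(f-h)>\nu(h)$ for every valuation $\nu$ trivial on $\QQ(t)$ with $\nu(h)<0$. Let $Z$ be a set of complex points on which $|t_j|\le1$, $|f|\ge2$ and $|h|\le C|f|$. Then there is $F\in R$ such that $R$ is finite over $\ZZ[t,F]$ and $|F|>1$ on $Z$.
\end{lemma}
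\begin{proof}
Consider the normalization of $\PP^1\times\PP^{n-1}$ in the fraction field of $R$. Let $H_1$ and $H_2$ be the pullbacks of the divisors $h=\infty$ and $t=\infty$. Put $V_{j,l}=\{x\in R:\dv x+jH_1+lH_2\ge0\}$, which is zero for $j<0$. By hypothesis, $r=f-h\in V_{1-1/q,e}\otimes\QQ$ for some positive integers $q,e$.

The ring $\bigoplus V_{j,l}$, over $j\in\frac1q\ZZ_{\ge0}$ and $l\in\ZZ_{\ge0}$, is integral over the bihomogeneous coordinate ring of $\PP^1\times\PP^{n-1}$, hence finite over it. So there are finitely many $\beta\in V_{j_\beta,l_\beta}$ such that $V_{j,l}$ is spanned by terms $c(t)h^i\beta$ with $i+j_\beta\le j$ and $\deg c\le l$. Here $i+j_\beta$ and $\deg c+l_\beta$ bound the two pole orders of such a term. On $Z$ we have $|\beta|\le C|f|^{j_\beta}$.

Fix an integer $k$, and put
\[\mathcal W_m=\sum_{i\ge m}V_{k-i/q,\,ei}\otimes\RR.\]
Let $x\in\mathcal W_m$. Modulo $\mathcal W_{m+1}$, it is a sum of terms $c(t)h^i\beta$ with $i+j_\beta=k-m/q$ and $\deg c+l_\beta\le em$. Write $c=c'+c''$, where $c'$ has integer coefficients and $c''$ has coefficients in $[0,1)$. Expanding $f^i=(h+r)^i$ shows that $c''(f^i-h^i)\beta\in\mathcal W_{m+1}$. Therefore
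\[x-\sum c'h^i\beta-\sum c''f^i\beta\in\mathcal W_{m+1}.\]
The first sum lies in $R$. The second involves $O(m^{n-1})$ monomials in $t$, so it is at most $Cm^{n-1}|f|^{k-m/q}$ on $Z$, with $C$ independent of $k$.

Choose $m_0\ge1$ with $\sum_{m\ge m_0}Cm^{n-1}2^{-m/q}\le\frac12$. By iteration, each $x\in\mathcal W_{m_0}$ is within $\frac12|f|^k$ on $Z$ of an element of $R$ whose pole is less than $kH_1$ along every component of $H_1$. Now
\[f^k\in h^k+\sum_{1\le i<m_0}\binom ki h^{k-i}r^i+\mathcal W_{m_0}.\]
For sufficiently divisible $k$, the binomial coefficients clear the denominators of the middle terms. We obtain $F\in R$ with $|F-f^k|\le\frac12|f|^k$ on $Z$, and with $F/h^k=1$ along $H_1$ over $\Aff^{n-1}$. The first property gives $|F|>1$ on $Z$. The second shows that $(t,F)$ is proper, hence finite.
\end{proof}

\begin{proof}[Proof of Theorem A]
Assume (2), and suppose $\sup_K|f|<1$. Take $\Omega=\{|f|<1\}$. The preimages under $\pi$ of points whose coordinates are roots of unity are integral and Zariski dense. All their conjugates over the fraction field of $O$ lie in $\Omega$. At such a point, the value of $f$ is an algebraic integer whose norm has absolute value less than $1$, so it is zero. Hence $f=0$.

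Assume (1), and make the choices of \S\ref{s:geom} and \S\ref{s:prob}. Hypothesis (H) holds by Lemma~\ref{H}. By \eqref{gap}, Proposition~\ref{core} applies to $G=\sum b_iD_i$, with $m_2>0$. Fix $d$ so large that it applies with $G'=M=\sum b_i^SD_i$.

The conditions that a combination of the $D_i$ have degree zero on the vertical components of $\fB$ are rational linear equations. So $M$ is a limit of positive rational combinations $M'$ satisfying them. The heights of the $\fB_i$ for $(M',g^S_{M'}+1)$ tend to zero as $M'\to M$. Lemma~\ref{unit} therefore supplies the divisors $M_N$ and the sections $h_N\in\cO(U)$ required by Proposition~\ref{core}, with $\gamma=1$.

We get a function $f$ that agrees with $h=h_N^k$ on $\cS_\infty$, as a section of $kM_N$, and satisfies $|f|>2$ on
\[Z=\{|t_j|\le1\text{ for all }j\}\cap\{\varrho\ge a'\}.\]
Since $O\otimes\QQ$ is dense in $\CC$, a small change of $f-h$ makes $f\in\cO(U)\otimes\QQ$. The closure of $Z$ in $\cS$ is compact and the section $f$ has no zero on it, so $|h|\le C|f|$ on $Z$.

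Lemma~\ref{patch} now gives $F\in\cO(U)$ such that $\pi=(t_1,\dots,t_{n-1},F)$ is finite and $|F|>1$ on $Z$. Thus $\pi^{-1}(\DD^n)\subset\{\varrho<a'\}\subset\Omega$.
\end{proof}

\section{Examples}\label{s:ex}

\begin{example}\label{ex:cap}
Let $U=\Aff^2_O$ and $K=\{|x-\frac12|\le\frac1{10},\ |y|\le R\}$, with the unit polydiscs at the finite places. The sectional capacity for the line at infinity tends to infinity with $R$. But $|2x-1|\le\frac15$ on $K$, so condition (2) of Theorem~A fails for every $R$. Large sectional capacity alone therefore does not produce finite morphisms in dimension two.
\end{example}

\begin{example}
Let $U=\Aff^n_O$, let $K$ satisfy (1), and let $\Omega$ be a bounded neighborhood of $K$. Take $\pi=(\pi_1,\dots,\pi_n)$ as in Theorem~A. As $\pi$ is finite, outside $\Omega$ we have $\max|\pi_j|\ge1+c$ and $\max|\pi_j(x)|\ge c|x|^c$. So for large $m$, the finite endomorphism $(\pi_1^m,\dots,\pi_n^m)$ of $\Aff^n_O$ sends every point outside $\Omega$ to infinity under iteration. Its filled Julia set lies in $\Omega$. For monic polynomials in one variable, a statement of this kind was proved by Bayraktar and Efe~\cite{BayE}.
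\end{example}

\end{document}
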